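\documentclass[12pt,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,width=16.2cm,top=3cm,bottom=3cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\mA}{\mathcal A}
\newcommand{\mD}{\mathcal D}
\newcommand{\mE}{\mathcal E}
\newcommand{\mF}{\mathcal F}
\newcommand{\mN}{\mathcal N}
\newcommand{\tF}{\widetilde F}
\newcommand{\tT}{\widetilde t}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\title[Interpolation at random points]{Interpolation at random points
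associated\\ with an ample line bundle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $L$ be an ample line bundle over a projective manifold $X$ of dimension
$n$, with a real analytic metric of positive curvature. Draw exactly
$\dim H^0(X,L^p)$ points independently from the equilibrium measure. We prove
that, for $n\geq2$, their Lebesgue constant is at most $\exp((\log p)^A)$ with
overwhelming probability. Independent points thus come close to the polynomial
bound enjoyed by Fekete points. This fails on curves, where the Lebesgue
constant reaches $\exp(c\sqrt p)$. We also show that the hypersurface through
all the points but one approaches the solution of the Calabi--Yau equation at
the speed $1/p$ up to logarithmic factors. The power of $p$ is optimal. The
proofs rest on a sharp Schwarz inequality for Bergman functions with random
zeros, and on a converse to it.
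\end{abstract}

\maketitle

\noindent
{\bf Classification AMS 2020:} 32U15 (32L05, 41A05, 60B20).

\medskip\noindent
{\bf Keywords:} Lebesgue constant, Fekete points, random Vandermonde matrix,
Bergman kernel, Calabi--Yau equation.

\tableofcontents

\noindent
{\bf Notation.} The letter $X$ stands for a connected projective manifold of
dimension $n$ and $L$ for an ample line bundle over $X$. It carries a smooth
Hermitian metric $h$ whose first Chern form $\omega$ is K\"ahler. The
equilibrium measure $\mu$ is the probability measure proportional to
$\omega^n$. Put
$$N=N_p:=\dim H^0(X,L^p)=\frac{p^n}{n!}\int_X\omega^n+O(p^{n-1}).$$
For a section $f$ of $L^p$, we write $|f|$ for its pointwise norm,
$\|f\|_\infty:=\max|f|$ and $\|f\|^2:=N\int|f|^2d\mu$.

At each $x\in X$ we fix a {\it normal chart}. It consists of coordinates $z$
centered at $x$ and of a frame of $L$ with squared norm $e^{-\phi}$, where
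$\phi=|z|^2+O(|z|^3)$, all bounds being uniform in $x$. So
$\omega=\frac{i}{2\pi}\partial\overline\partial\phi$. A function $u$ is
{\it $p\omega$-p.s.h.} if $u+p\phi$ is plurisubharmonic (p.s.h.) in these
charts; $\log|f|^2$ is an example. The Riemannian distance $d$ is rescaled so
that $d(x,z)=\sqrt p\,|z|(1+O(|z|))$, and $B(x,r)$ is the ball for $d$. A
{\it configuration} is a finite list of points of $X$. The union of two of
them is written $Y+Y'$.

\medskip\noindent
{\bf Some remarks.} The integer $p$ is always large. The positive constants
$c,C$ depend only on $(X,L,h)$ and may change from line to line. Constants
with an index, and a small constant $\epsilon>0$, stay fixed. We write
$a\asymp b$ for $cb\leq a\leq Cb$.

\section{Introduction}

A homogeneous polynomial of degree $p$ on $\C^{n+1}$ is determined by its
values at $N=\binom{p+n}{n}$ generic points of the unit sphere $S$. The basic
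problem of interpolation theory is to choose these points so that the values
also control the size of the polynomial. Fekete points, which maximize the
Vandermonde determinant, do so up to a factor $N$, but they solve a difficult
optimization problem.

The simplest alternative is to draw the points independently. In one variable
this works very badly: Tucci and Whiting showed that the least singular value
of a square random Vandermonde matrix on the circle is exponentially small in
$\sqrt N$ \cite{TW}. Random sampling is therefore commonly used with about
$N\log N$ points, see e.g.\ Cohen and Migliorati \cite{CM}. We show that the
picture changes in higher dimension.

\begin{theorem}\label{th_sphere}
Let $n\geq2$ and let $x_1,\ldots,x_N$ be $N=\binom{p+n}{n}$ independent
uniformly distributed points of $S\subset\C^{n+1}$. There is $A=A(n)$ such
that for $p$ large, with probability at least $1-e^{-(\log p)^2}$, every
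homogeneous polynomial $P$ of degree $p$ satisfies
$$\max_S|P|\leq e^{(\log p)^A}\max_{1\leq j\leq N}|P(x_j)|.$$
\end{theorem}

The symmetry of the sphere plays no role here, and we now pass to an arbitrary
triple $(X,L,h)$.

\begin{definition}
Let $x_1,\ldots,x_N\in X$ be such that no non-zero element of $H^0(X,L^p)$
vanishes at all of them. Their {\it Lagrange sections} $\ell_j$ are defined,
up to unimodular factors, by $|\ell_j(x_k)|=\delta_{jk}$. Their {\it Lebesgue
constant} is $\Lambda_p:=\max_X\sum_j|\ell_j|$. This is the best constant in
the inequality $\|f\|_\infty\leq\Lambda_p\max_j|f(x_j)|$ for
$f\in H^0(X,L^p)$.
\end{definition}

From now on, $x_1,\ldots,x_N$ are independent random points of law $\mu$, so
that $\Lambda_p$ is almost surely defined. The following is our main theorem.
Theorem \ref{th_sphere} is the case of the Fubini--Study metric on
$\mathcal O(1)$.

\begin{theorem}\label{th_main}
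Assume that $n\geq2$ and that $h$ is real analytic. Put $A:=6n(3n+7)$. Then,
for $p$ large,
$$\Prob\big\{\Lambda_p\leq e^{(\log p)^A}\big\}\geq1-e^{-(\log p)^2}.$$
\end{theorem}

The next elementary statement shows that one cannot hope for less than a
polynomial bound, and that the hypothesis $n\geq2$ is necessary.

\begin{proposition}\label{prop_lower}
For all integers $n,k\geq1$, we have $\Prob\{\Lambda_p<k\}\leq k/(N+1)$. If
$n=1$, then $\Prob\{\Lambda_p\geq e^{c\sqrt p}\}\geq1/3$ for $p$ large.
\end{proposition}

These questions have a geometric side. Let $f_p$ be the section vanishing at
$x_1,\ldots,x_{N-1}$, normalized by $\|f_p\|_\infty=1$, and let $[f_p=0]$ be
the current of integration on its divisor. This divisor depends only on $L$
and $\mu$. By Yau's theorem \cite{Yau}, every smooth volume form of mass 1 is
the measure $\mu$ of a unique K\"ahler form $\omega\in c_1(L)$, which is real
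analytic if $\mu$ is. Berman conjectured that a potential of $\omega$ is
recovered as the limit of $p^{-1}\E\log|f_p|^2$, suitably normalized
\cite{Berman,Berman2}. On a Calabi--Yau manifold, this is a formula for the
Ricci-flat metric. We obtain the convergence with a speed, and without taking
the expectation.

\begin{corollary}\label{cor_speed}
Under the hypotheses of Theorem \ref{th_main}, with probability at least
$1-e^{-(\log p)^2}$ we have
$$\frac cp\leq\Big\|\frac1p\log|f_p|\Big\|_{L^1(\mu)}
\leq\frac{(\log p)^A}{p}\,.$$
On this event,
$|\langle p^{-1}[f_p=0]-\omega,\Psi\rangle|
\leq C\|\Psi\|_{\mathcal C^2}(\log p)^A/p$
for every test $(n-1,n-1)$-form $\Psi$.
\end{corollary}

For a given test form, analyticity is not needed and the estimates are more
precise.

\begin{theorem}\label{th_smooth}
Let $n\geq1$ and let $h$ be smooth. There are real constants $b_p$ such that
$$\big\|p^{-1}\E\log|f_p|-b_p\big\|_{L^1(\mu)}\leq C\,\frac{\log p}{p}\,.$$
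Moreover, for every real test form $\Psi$ with
$\|\Psi\|_{\mathcal C^2}\leq1$,
$$\operatorname{Var}\big\langle p^{-1}[f_p=0],\Psi\big\rangle
\leq C\,\frac{(\log p)^2}{p^n}\,.$$
\end{theorem}

Fekete points equidistribute by the theorem of Berman, Boucksom and Witt
Nystr\"om \cite{BBW}. The speed was estimated by Lev and Ortega-Cerd\`a for
positive metrics \cite{LO}, and by Dinh, Ma and Nguy\^en for weighted compact
sets \cite{DMN}. The latter paper, which is our starting point, suggests that
a finer knowledge of Bergman kernels should bear on sampling and
interpolation. The method of \cite{BBW,DMN} controls the Vandermonde
determinant, that is, the product of $N$ singular values. Theorem
\ref{th_main} concerns the smallest one.

Our approach is to study Bergman functions of sections with prescribed random
zeros, at all scales. A ball of radius $\sqrt s$ contains about $s^n/n!$ of
the points, as many as there are monomials of degree at most $s$. This number
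fluctuates by $s^{n/2}$, while one unit of degree is worth $s^{n-1}$
conditions. For $n\geq2$, the fluctuation thus amounts to a bounded change of
degree. Two inequalities turn this count into estimates for the mean growth of
$\log|f_p|$, conditionally on the points outside the ball. They show that an a
priori bound $e^H$ for the inverse Gram matrix improves itself to $e^{H/2}$,
until $H$ is a power of $\log p$.

Several ingredients come from elsewhere. The discs of Lemma \ref{lem_discs}
are those of Ross and Witt Nystr\"om \cite{RW}, and we handle them with the
symplectic formalism of Semmes and Donaldson \cite{Semmes,Donaldson}. The
vanishing order used in Proposition \ref{prop_Schwarz} is the principle of
interpolation determinants \cite{BP,Laurent}. The converse inequality uses
Berndtsson's convexity theorem \cite{Berndtsson}. Lemma \ref{lem_sprinkle} is
a form of the sprinkling method of percolation theory, and
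\eqref{eq_infrared} is an analogue of the infrared bound of \cite{FSS}. The
tools are set up in Section 2 and the results above are proved in Section 3.

\section{Holomorphic discs, Bergman functions and Schwarz inequalities}

We first recall some standard facts on a $p\omega$-p.s.h.\ function $u\leq0$.
By the submean inequality in a normal chart, $u(y)$ is at most
$Cr^2$ plus $(1-Cr/\sqrt p)$ times the mean of $u$ on $B(y,r)$, for
$r\leq c\sqrt p$. If $\sup u=0$, then by \cite[Theorem 4.4.5]{Hormander} and
\cite{Tian},
\begin{equation}\label{eq_Skoda}
\int_Xe^{-cu/p}d\mu\leq C.
\end{equation}
The local form of this estimate reads as follows, after rescaling. If
$r\leq c\sqrt p$ and $u\geq-Cr^2$ at some point of $B(y,r)$, then
$e^{-cu/r^2}$ has bounded mean on $B(y,r)$. Finally, for an integrable
function $g$ with $\sup g=0$ and a number $b>0$,
\begin{equation}\label{eq_chain}
g(y)\leq c\int_{B(y,c\sqrt p)}g\,d\mu+b\ \text{ for all }y
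\quad\Longrightarrow\quad\int_Xg\,d\mu\geq-Cb.
\end{equation}
Indeed, $X$ being connected, a bounded number of iterations of the hypothesis
produces an integral kernel which is bounded below on $X\times X$.

\subsection{Polar coordinates for a K\"ahler form}

Fix $x\in X$ and its normal chart. All estimates are uniform in $x$.

\begin{lemma}\label{lem_discs}
There are $\C^n$-valued maps $\gamma(\zeta,v)$ and $\xi(\zeta,v)$, smooth in
$v$ near $0\in\C^n$ and defined for $0<|\zeta|\leq1$, with the following
properties. If $h$ is real analytic, they are defined for $0<|\zeta|<2$.
\begin{enumerate}
\item[a)] $\gamma/\zeta=v+O(|v|^2)$ and $\zeta\xi=\bar v+O(|v|^2)$ are
holomorphic in $\zeta$, also at $0$, and
$\xi=\frac{\partial\phi}{\partial z}(\gamma)$ for $|\zeta|=1$.
\item[b)] $(\gamma,\xi)(e^{i\theta}\zeta,v)=(\gamma,\xi)(\zeta,e^{i\theta}v)$.
\item[c)] Put $T:=\gamma(1,\cdot)$. Then $T^*\omega$ is invariant under
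$v\mapsto e^{i\theta}v$, and there is a smooth invariant function
$m_0=|v|^2+O(|v|^3)$ such that
$$\sum d\xi_k\wedge d\gamma_k=2\pi i\,T^*\omega+dm_0\wedge d\zeta/\zeta.$$
\item[d)] The mean of $\xi\cdot\zeta\partial_\zeta\gamma$ on $|\zeta|=1$ is
$m_0(v)$, and $\int_{m_0\leq s}T^*\omega^n=s^n$ for small $s$.
\end{enumerate}
\end{lemma}

\proof
We work in the Sobolev space $W^{5,2}$ of the unit circle. In the analytic
case, we use instead the Banach algebra of series $\sum c_k\zeta^k$ with
$\sum2^{|k|}|c_k|<\infty$. We look for $\gamma=\zeta v+w$, with
$w=\sum_{k\geq2}c_k\zeta^k$, such that the Fourier coefficients of index
$\leq-2$ of $\xi:=\frac{\partial\phi}{\partial z}(\gamma)$ vanish. The
linearization of this equation at $v=w=0$ is $\overline w=0$. The implicit
function theorem gives a), and uniqueness gives b).

For fixed $\zeta$, consider the 2-form
$\Omega_\zeta:=\sum d_v(\zeta\xi_k)\wedge d_v(\gamma_k/\zeta)$ in the variable
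$v$. It depends holomorphically on $\zeta$. For $|\zeta|=1$, it is the
pull-back of $d\partial\phi=2\pi i\,\omega$, hence purely imaginary. So
$\Omega_\zeta=\Omega_1$ for all $\zeta$, and $T^*\omega$ is invariant. Let
$\mathcal R$ be the generator of the rotations. Define $m_0$ by $m_0(0)=0$ and
$dm_0=i\,\iota_{\mathcal R}\Omega_1$. By b), $i\zeta\partial_\zeta$ and
$\mathcal R$ act in the same way on $(\gamma,\xi)$, and c) follows.

Integrate c) over the product of the unit circle with a path from $0$ to $v$.
Stokes' formula gives the first assertion in d). The second is the
Duistermaat--Heckman formula \cite{DH} near an isolated fixed point with all
weights equal to 1.
\endproof

For $y=T(v)$, put $m(y):=p\,m_0(v)$ and
$\Xi(y):=\frac{d}{d\tau}\big|_{\tau=0}\gamma(e^{\tau/2},v)$. Then
$m=d(x,\cdot)^2(1+O(|z|))$, and $\Xi$ is half the Euler vector field up to
$O(|z|^2)$. By d), the mean of $\Xi(p\phi)$ on a rotation orbit is $m$. For
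$s\leq\epsilon p$, define
$$D(s):=\{m\leq s\},\qquad\sigma_s:=\frac{\mu|_{D(s)}}{\mu(D(s))},\qquad
[g]_s:=\int g\,d\sigma_s.$$
The volume $\mu(D(s))$ is exactly proportional to $s^n$, and
$N\mu(D(s))=\frac{s^n}{n!}(1+O(1/p))$. Hence $[m]_s=\frac n{n+1}s$.

Let $a_s:=\big(\min(2^n,(s/m)^n)-1\big)_+$, extended by 0 outside $D(s)$. With
$\dv$ the divergence for $\mu$, define
\begin{equation}\label{eq_I}
I_s(g):=-\frac1n\big[g\,\dv(a_s\Xi)\big]_s=\frac1n[a_s\,\Xi g]_s
=\int_{s/2}^s[\Xi g]_{s'}\frac{ds'}{s'}\,.
\end{equation}
The first expression makes sense for $g\in L^1$, the others for
$g\in W^{1,1}$. We have $\dv\Xi=n+O(|z|)$ and $\Xi m=m(1+O(|z|))$. Therefore
\begin{equation}\label{eq_I2}
I_s(g)=[g]_s-[g]_{s/2}+O\big(\sqrt{s/p}\,\big)\,[\,|g|\,]_s.
\end{equation}

Assume for a moment that $h$ is real analytic. Let $a$ be a function of $m$,
zero for $m\geq s$, with $0\leq a\leq C$ and $|a'|\leq C/s$. For complex
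$\tau$ with $|\re\tau|$ small, put
$$\Phi_\tau(y):=\gamma\big(e^{\tau a(m(y))/2},v\big),\qquad y=T(v),$$
and $\Phi_\tau:=\mathrm{id}$ outside $D(s)$. This map is holomorphic in $\tau$
and $\Phi_\tau=\Phi_{\re\tau}\circ\Phi_{i\im\tau}$. The last factor rotates
each orbit rigidly, so it preserves all the measures $\sigma_{s'}$. For $\tau$
real, $\Phi_\tau-\mathrm{id}$ has Lipschitz constant $O(\tau)$. Thus
$\Phi_\tau$ is a bi-Lipschitz homeomorphism, and the density of
$(\Phi_\tau)_*\mu$ at $\Phi_\tau(y)$ is $1-\tau\dv(a\Xi)(y)+O(\tau^2)$. When
$a=a_s$, the values of this divergence at $y$ and $\Phi_\tau(y)$ differ by
$O(\tau)$, outside a set of $\sigma_s$-measure $O(\tau)$. In that case, for
$g$ bounded,
\begin{equation}\label{eq_flow}
[g\circ\Phi_\tau]_{4s}=[g]_{4s}+n4^{-n}\tau I_s(g)+O(\tau^2\|g\|_\infty).
\end{equation}

\subsection{Gram determinants and Bergman functions}

Let $K$ be the reproducing kernel of $H^0(X,L^p)$ for $\|\cdot\|$. We will use
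the estimates
\begin{equation}\label{eq_kernel}
|K(y,y)|=1+O(1/p),\qquad|K(y,y')|\leq Ce^{-c\,d(y,y')^2}.
\end{equation}
The first holds for $h$ smooth, see \cite{MM}. The second holds for $h$ real
analytic \cite[Corollary 1.4]{HX}. Fix the parameters
\begin{equation}\label{eq_param}
\delta:=(\log p)^{-3n-7},\qquad\kappa:=\delta^{-3n},\qquad
\lambda:=\delta^{-5n},\qquad\delta^{-6n}\leq H\leq p^2,
\end{equation}
where $H$ will vary. Note that $\log N$, $\kappa$ and $\delta^{-4n}$ are at
most $\delta H$.

A {\it weight} is a Borel function $\psi:X\to[-H,0]$. It defines the norm
$\|f\|_\psi^2:=N\int|f|^2e^{-\psi}d\mu$. For a configuration $Y$, let
$G_\psi(Y)$ be the matrix of the corresponding reproducing kernel on $Y$,
written with unit vectors in the fibers. We have
$e^{-H}G_0\leq G_\psi\leq G_0$. Put
$$F(Y):=\log\det G_\psi(Y),\qquad
\tF(Y):=\log\det\big(G_\psi(Y)+e^{-3H}\big),$$
$$t_Y(y):=F(Y+y)-F(Y),\qquad\tT_Y(y):=\tF(Y+y)-\tF(Y).$$
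The weight is $\psi=0$ unless we say otherwise. When $G_\psi(Y)$ is
invertible, $e^{t_Y}$ is the Bergman function of the sections vanishing on
$Y$:
$$e^{t_Y(y)}=\max\big\{|f(y)|^2:\ f|_Y=0,\ \|f\|_\psi\leq1\big\}.$$
Both $e^{t_Y}$ and $e^{\tT_Y}$ are Schur complements. So they decrease when
points are added to $Y$, and
\begin{equation}\label{eq_bounded}
t_Y\leq\tT_Y,\qquad-3H\leq\tT_Y\leq1.
\end{equation}
In particular, adding a point changes $\tF$ by at most $3H$.

\begin{lemma}\label{lem_sprinkle}
Fix a weight and a configuration $Y_0$. Consider $M$ independent, identically
distributed points with labels in $\{0,1,2\}$. Suppose that the label $1$ has
probability $\theta$ and that a point with this label has law $\nu$. Let $Y'$
consist of $Y_0$ and the points labelled $0$, and $Y''$ of $Y'$ and the points
labelled $1$. Put $\Delta:=\E\big(\tF(Y'')-\tF(Y')\big)$. Then
$$\Delta\leq\theta M\,\E\int\tT_{Y'}\,d\nu+CH\sqrt M,$$
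and with probability at least $1-e^{-\lambda}$,
$$\theta M\int\tT_{Y''}\,d\nu\leq\Delta+CH\sqrt{\lambda M}.$$
\end{lemma}

\proof
Condition on the labels and on $Y'$. The points $y_1,\ldots,y_k$ labelled 1
are then independent of law $\nu$. We have
$\tF(Y'')-\tF(Y')=\sum g_i(y_i)$, where $g_i:=\tT_{Y'+y_1+\cdots+y_{i-1}}$
lies between $\tT_{Y''}$ and $\tT_{Y'}$. Since
$\E|k-\theta M|\leq\sqrt M$, the first assertion follows.

For the second, we use the inequalities of Azuma, McDiarmid and Hoeffding
\cite{McDiarmid}. By \eqref{eq_bounded}, each of the three quantities
$$\sum_i\Big(g_i(y_i)-\int g_i\,d\nu\Big),\qquad\tF(Y'')-\tF(Y')-\Delta,
\qquad H(k-\theta M)$$
is $O(H\sqrt{\lambda M})$ outside an event of probability $e^{-\lambda}/3$.
\endproof

We will apply this with $M\asymp s^n$ and $\theta\asymp\kappa/s$. When
$n\geq2$, the error after division by $\theta M$ is
\begin{equation}\label{eq_error}
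\frac{H\sqrt{\lambda M}}{\theta M}\leq CH\delta^{n/2}s^{1-n/2}\leq C\delta H.
\end{equation}
Call an integer $M$ {\it regular for $s$} if
$|M-s^n/n!|\leq\kappa s^{n-1}$. The next lemma compares random points with
Fekete points.

\begin{lemma}\label{lem_Fekete}
Let $H\leq s\leq\epsilon p$ and $s/2\leq s''\leq s$. Let $Y$ consist of $M+1$
independent points of law $\sigma_s$, with $M$ regular for $s$. Then
$\E\tF(Y\cap D(s''))\geq-C\delta Hs^n$.
\end{lemma}

\proof
Let $P$ be a Fekete configuration. By \cite[Theorem 1]{LO},
\begin{equation}\label{eq_LO}
\#\big(P\cap B(y,r)\big)=(1+O(1/r))\,N\mu(B(y,r))
\end{equation}
uniformly in $y$ and $r$. The Lagrange sections of $P$ have sup-norm 1, so the
trace of $G_0(P)^{-1}$ is at most $N^2$. Hence $P':=P\cap D(s'')$ satisfies
$F(P')\geq-Cs^n\log N$.

Put $\rho:=\delta^{-2}$. Move the points $y\in P'$ independently, each one to
a Lebesgue-uniform point of the ball $\{\sqrt p|z|<\rho\}$ of its normal
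chart. Call the result $P''$. The function $F$ is $p\omega$-p.s.h.\ in each
point, so
$$\E\tF(P'')\geq\E F(P'')\geq F(P')-C\rho^2s^n\geq-C\delta Hs^n.$$
By \eqref{eq_bounded}, it remains to couple $P''$ and $Y\cap D(s'')$ so that,
on average, they differ by $O(\delta s^n)$ points.

Consider the Voronoi cells of a maximal $\delta^{-1}$-separated subset of $X$.
Each cell $W$ has $N\mu(W)\asymp\delta^{-2n}$. Up to $O(\delta)$ in total
variation, the new position of $y$ is $\mu$-uniform on the union of the cells
with center in $B(y,\rho)$. So we may use this law instead. The cells meeting
the $2\rho$-neighborhood of $\partial D(s'')$ receive on average
$O(\rho s^{n-1/2})=O(\delta s^n)$ points. In any other cell
$W\subset D(s'')$, the number of points of either configuration has mean
$(1+O(\delta))N\mu(W)$, by \eqref{eq_LO} or by regularity. Its standard
deviation is $O(\sqrt{N\mu(W)})=O(\delta N\mu(W))$. Given these numbers, the
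points are independent and $\mu$-uniform in their cells. Matching them cell by
cell gives the coupling.
\endproof

\subsection{A Schwarz inequality and its converse}

The first inequality holds whatever the weight and the fixed zeros are.

\begin{proposition}\label{prop_Schwarz}
Fix a weight and a configuration $Y_0$ with $F(Y_0)>-\infty$. Let
$\sigma\leq b\,\sigma_s$ be a probability measure whose density is a function
of $m$. Let $Y$ consist of $M$ independent points of law $\sigma$, with
$\#Y_0+M<N$. Then $U:=\E\,t_{Y_0+Y}$ satisfies
$$b\Big([\Xi U]_s+\frac n{n+1}s\Big)\geq
\max\Big(0,\ \frac n{n+1}(n!M)^{1/n}-n\Big).$$
\end{proposition}

\proof
Let $(g_i)$ be an orthonormal basis of the sections vanishing on $Y_0$, seen
as functions in the chart. By the Cauchy--Binet formula,
$$w(y_0,\ldots,y_M):=F(Y_0+y_0+\cdots+y_M)-F(Y_0)+p\sum\phi(y_j)
=\log\sum_{\#J=M+1}\big|\det(g_i(y_j))_{i\in J}\big|^2.$$
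This function is p.s.h. Take $y_j=T(v_j)$ independent of law $\sigma$. The
expectation of $w(\gamma(\zeta,v_0),\ldots,\gamma(\zeta,v_M))$ is subharmonic
and radial in $\zeta$. So it is a convex function of $\tau=\log|\zeta|^2\leq0$.

Let $d_1\leq d_2\leq\cdots$ be the degrees of the monomials in $n$ variables.
After a triangular change of basis, any $M+1$ linearly independent functions
vanish at 0 to orders at least $d_1,\ldots,d_{M+1}$. So each determinant is
$O(|\zeta|^{\sum d_i})$, and all slopes of our convex function are at least
$\sum d_i$. Since $w\in W^{1,1}$, its slope at $\tau=0$ is
$(M+1)\int\Xi(U+p\phi)\,d\sigma$. Now $i\leq\binom{d_i+n}n$ gives
$d_i\geq(n!\,i)^{1/n}-n$. Therefore
$$\int\Xi(U+p\phi)\,d\sigma\geq\frac n{n+1}(n!M)^{1/n}-n.$$
Circle means of subharmonic functions increase with the radius. So
$\Xi(U+p\phi)$ has non-negative integral against the invariant measures
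$\sigma$ and $b\sigma_s-\sigma$. We conclude using
$[\Xi(p\phi)]_s=[m]_s$.
\endproof

The converse needs a lower bound for the Gram matrix of the fixed zeros. The
point is that this bound restricts the scale, but does not enter the
conclusion.

\begin{proposition}\label{prop_converse}
Assume that $h$ is real analytic. Let $C_1$ be a large constant, $s\geq C_1H$
and $2s\leq s'\leq4s\leq\epsilon p$. Let $Y_0$ be a configuration outside
$D(s')$ such that $G_0(Y_0)\geq e^{-H}$ and $M:=N-1-\#Y_0$ is regular for
$s'$. Let $Y=(y_0,\ldots,y_M)$ be independent points of law $\sigma_{s'}$ and
$U:=\E\,t_{Y_0+y_1+\cdots+y_M}$. Then
$$I_s(U)\leq C\Big(\kappa+\frac{F(Y_0)-\E F(Y_0+Y)}{M+1}\Big).$$
\end{proposition}

\proof
We bound $[a\,\Xi U]_{s'}$ for smooth functions $a$ as in Subsection 2.1, and
then let $a$ tend uniformly to $a_s$. Put $\beta(m):=\int_m^sa$, extended by 0
for $m\geq s$, so that $0\leq\beta\leq Cs$.

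We first deform the metric along the flow $\Phi_\tau$. Substitute
$\zeta=e^{\tau a/2}$, with $\tau$ real, in Lemma \ref{lem_discs} c) and take
real parts. We find that $2\re(\xi\cdot d\gamma)+p^{-1}\beta\,d\tau$ is a
closed form in $(\tau,v)$. Write its primitive as $\phi_\tau(\Phi_\tau(y))$,
with $\phi_0=\phi$. At the point $\Phi_\tau(y)$ we then have
$$\frac{\partial\phi_\tau}{\partial z}=\xi(e^{\tau a/2},v),\qquad
\frac{\partial\phi_\tau}{\partial\tau}=\frac{\beta(m(y))}p\,.$$
Thus $\phi_\tau=\phi$ outside $D(s)$ and
$\|\phi_\tau-\phi\|_{\mathcal C^2}=O(\tau)$. For $\tau\geq0$, we also have
$0\leq p(\phi_\tau-\phi)\leq C\tau s$.

Now let $\tau$ be complex. By Lemma \ref{lem_discs} b), the
$(1,0)$-derivatives of $(\tau,z)\mapsto\phi_{\re\tau}(z)$ are holomorphic
along the curves $\tau\mapsto(\tau,\Phi_\tau(y))$. So these curves are tangent
to the kernel of the Levi form of this function. The form is positive in $z$
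for $|\re\tau|$ small. Hence the function is p.s.h., and harmonic along the
curves.

Fix $p_0$ such that $L^{p_0}\otimes K_X^{-1}$, with the metric induced by $h$
and $\mu$, is positively curved. Define an operator $T_\tau$ on $H^0(X,L^p)$
by
$$\langle T_\tau f,f\rangle
:=N\int|f|^2e^{-(p-p_0)(\phi_\tau-\phi)}d\mu.$$
By Berndtsson's theorem \cite{Berndtsson}, the direct image of the relative
canonical bundle twisted by a semi-positive line bundle is semi-positive. In
our case, this implies that $\log\det T_\tau$ is concave in real $\tau$. Its
derivative at 0 is given by \eqref{eq_kernel}. Since $s\leq p$, we get for a
small constant $\tau_0>0$
\begin{equation}\label{eq_detT}
\log\det T_{\tau_0}\leq-\tau_0N\int\beta\,d\mu+Cs^n.
\end{equation}

Let $V$ be the space of sections vanishing on $Y_0$. A unit vector
$f\in V^\perp$ is a combination of the kernels $K(\cdot,y)$, $y\in Y_0$, whose
coefficients have squared $\ell^2$-norm at most $e^H$. By \eqref{eq_kernel},
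$|f|^2\leq CNe^{H-cs}$ on $D(s)$. Since $e^{-C\tau_0s}\leq T_{\tau_0}\leq1$,
$$\big\langle(T_{\tau_0}^{-1}-1)f,f\big\rangle\leq
e^{C\tau_0s}N\int_{D(s)}|f|^2d\mu\leq\frac1N\,,$$
provided that $\tau_0$ is small and $C_1$ is large. Jacobi's identity for the
compressions to $V$ and $V^\perp$ gives
\begin{equation}\label{eq_Jacobi}
\det(T_{\tau_0}|_V)=\det T_{\tau_0}\cdot\det(T_{\tau_0}^{-1}|_{V^\perp})
\leq e\det T_{\tau_0}.
\end{equation}

Let $g_0,\ldots,g_M$ be an orthonormal basis of $V$, seen as functions in the
chart, and
$$\mD(\tau):=\E\Big(\log\big|\det g_i(\Phi_\tau y_j)\big|^2
-p\sum_j\phi_{\re\tau}(\Phi_\tau y_j)\Big).$$
This function is subharmonic and independent of $\im\tau$, hence convex. We
have
$$\mD(0)=\E F(Y_0+Y)-F(Y_0),\qquad\mD'(0)=(M+1)[a\,\Xi U-\beta]_{s'}.$$
As $\phi_{\tau_0}$ is bounded in $\mathcal C^2$, the submean inequality gives
$|f|^2e^{-p(\phi_{\tau_0}-\phi)}\leq C\langle T_{\tau_0}f,f\rangle$ everywhere.
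Hadamard's inequality then yields
$\mD(\tau_0)\leq C(M+1)+\log\det(T_{\tau_0}|_V)$. Insert \eqref{eq_detT} and
\eqref{eq_Jacobi} in $\tau_0\mD'(0)\leq\mD(\tau_0)-\mD(0)$. We obtain
$$(M+1)[a\,\Xi U]_{s'}\leq\big(M+1-N\mu(D(s'))\big)[\beta]_{s'}+Cs^n
-\mD(0)/\tau_0.$$
The first term on the right is $O(\kappa s^n)$ since $M$ is regular. This
gives the result.
\endproof

\section{Interpolation at random points}

Put $Z:=(x_1,\ldots,x_{N-1})$ and $u:=\log|f_p|^2$. So $\max u=0$, and $t_Z$
differs from $u$ by a constant. Until the proof of Corollary \ref{cor_speed}
is complete, we assume that $n\geq2$ and that $h$ is real analytic. Define
$$Q:=\log\big(2\,\|G_0(x_1,\ldots,x_N)^{-1}\|\big),\qquad
\chi:=Q\,\mathbf 1_{\{Q>H\}},\qquad\eta(H):=\E\chi.$$
The diagonal entries of the inverse Gram matrix are the numbers
$\|\ell_j\|^2$. Hence
\begin{equation}\label{eq_Q}
\max_j\log\|\ell_j\|_\infty^2\leq Q\leq\log(2N^2)
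+\max_j\log\|\ell_j\|^2_\infty,\qquad\log\|\ell_N\|_\infty^2=-u(x_N).
\end{equation}
Our aim is to bound $\eta(H/2)$ in terms of $\eta(H)$.

\medskip\noindent
{\bf Conventions.} A non-negative random variable, or an event, is
{\it negligible} if its expectation, or its probability, is at most
$$p^C\big(\eta(H)+e^{-(\log p)^3}\big).$$
The exponent $C$ never depends on $H$, on the center $x$ or on the scale. We
write $\alpha\preceq\alpha'$ if $(\alpha-\alpha')_+$ is negligible. When both
sides depend on a weight in a finite family, we require the maximum of
$(\alpha-\alpha')_+$ over the family to be negligible. This relation is
preserved by conditional expectations and by sums of $p^C$ terms. Variables
bounded by $p^C$ may be modified on a negligible event. This applies to
$[\,|u|\,]_s$ and $I_s(u)$ for $s\geq1$, by \eqref{eq_Skoda}.

Let $Y$ be part of $(x_1,\ldots,x_N)$. For every weight,
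$G_\psi(Y)\geq e^{-H-Q}$, and therefore
\begin{equation}\label{eq_soft}
0\leq\tF(Y)-F(Y)\leq N\log(1+e^{Q-2H})\leq1+N\chi.
\end{equation}
Since $\sigma_s\leq p^C\mu$, the variable $\chi$ remains negligible when $x_N$
is replaced by an independent point of law $\sigma_s$.

Given a center $x$, let $\mF_s$ be the $\sigma$-algebra recording which points
of $Z$ lie outside $D(s)$, with their positions and with any marks that we
attach to them. Given $\mF_s$, the other points are independent of law
$\sigma_s$. For $s\geq\delta^{-4n}$, their number is regular outside a
negligible event. Indeed, Bernstein's inequality bounds the probability of
this event by $2\exp(-c\kappa^2s^{n-2})$.

We also need {\it nets} of weights. Let $r\geq1/\delta$ and let $B$ be a ball
of radius at most $Cr/\delta$. There is a deterministic family $\mN$ of at
most $e^{\lambda/2}$ weights with the following two properties.
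\begin{enumerate}
\item[(N1)] If $g:X\to[-H,0]$ is $(H/r)$-Lipschitz, some $\psi\in\mN$
satisfies $\psi\geq g$ on $X$ and $\psi\leq g+C\delta H$ on $B$.
\item[(N2)] For all $\psi\in\mN$ and all $Y$, we have
$\tT_Y\leq\psi+C\delta H$ on $B$.
\end{enumerate}
To see this, cut the 1-neighborhood of $B$ into $O(\delta^{-4n})$ pieces of
diameter at most $\delta r$. Given $g$, define $\psi$ on each piece by rounding
$\sup g$ up to a multiple of $\delta H$, and put $\psi=0$ elsewhere. Property
(N2) follows from the submean inequality on balls of radius 1. Because of the
size of $\mN$, the conclusion of Lemma \ref{lem_sprinkle} holds for all
$\psi\in\mN$ at once, outside a negligible event. Note finally that
\begin{equation}\label{eq_dominate}
u\leq\psi\quad\Longrightarrow\quad\|f_p\|_\psi^2\leq N
\quad\Longrightarrow\quad u\leq\tT_Z+\log N.
\end{equation}

\subsection{Upper bounds for the interpolating section}

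We show here that $u$ has no high peaks. We consider the radii
$r=2^kr_0\leq\epsilon\sqrt p$, where $r_0:=\delta^{-2n}$. Put
$u_{r_0}:=\max(u,-H)$. For $r>r_0$, let $u_r$ be the smallest
$(H/r)$-Lipschitz function above $u_{r_0}$. These functions increase with $r$
and take values in $[-H,0]$. Let $\mA_rg(y)$ be the mean of $g$ on
$B(y,C_0r)$. The constant $C_0\geq1$ is chosen so that $\mA_rg$ is
$(H/2r)$-Lipschitz whenever $-H\leq g\leq0$.

\begin{lemma}\label{lem_submean}
Outside a negligible event, we have for all these radii
$$u_{2r}\leq(1-Cr/\sqrt p)\,\mA_ru_r+C\delta H\log p.$$
\end{lemma}

\proof
The right hand side is $(H/2r)$-Lipschitz and at least $-H$. So it suffices to
show that it dominates $u$. For $r=r_0$, this is the submean inequality, as
$r_0^2\leq\delta H$. Let $r>r_0$. Since $X$ is covered by $p^C$ balls of
radius $p^{-1/2}$, it is enough to treat the points $y$ of one such ball, of
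center $x$.

Choose $s_0=(C_0r)^2(1+Cr/\sqrt p)$ so that $D(s_0)$ contains $B(y,C_0r)$ for
all these $y$. Put $s_j:=2^{-j}s_0$, and define $J$ by
$r_0^2\leq s_J<2r_0^2$. Take a net $\mN$ for $r$ and for a ball of radius $Cr$
containing $D(s_0)$.

We mark the points of $Z$ independently. A point $w$ receives the mark
$j\in\{1,\ldots,J\}$ with probability $\kappa s_j^{-1}\mathbf 1_{D(s_j)}(w)$,
and the mark 0 otherwise. Let $Z_j$ consist of the points with mark at most
$j$, so that $Z_J=Z$. For $\psi\in\mN$, put $\alpha_j:=[\tT_{Z_j}]_{s_j}$.

\medskip\noindent
{\bf Claim.} For $1\leq j\leq J$, we have
$\alpha_j\preceq\big(1-C\sqrt{s_j/p}\big)\,
\E(\alpha_{j-1}\,|\,\mF_{s_{j-1}})+C\delta H$.

\medskip
Condition on $\mF_{s_{j-1}}$ and apply Lemma \ref{lem_sprinkle} with
$Y'=Z_{j-1}$, $Y''=Z_j$ and $\nu=\sigma_{s_j}$. By \eqref{eq_error},
\begin{equation}\label{eq_step}
\alpha_j\preceq\E\big([\tT_{Z_{j-1}}]_{s_j}\,\big|\,\mF_{s_{j-1}}\big)
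+C\delta H.
\end{equation}
Next, let $s_j\leq s'\leq s_{j-1}$. A point of law $\sigma_{s'}$ has mark at
least $j$ with probability
$\sum_{i\geq j}\kappa s_i^{-1}(s_i/s')^n\leq C\kappa/s'$. Condition on
$\mF_{s'}$ and on the number $M$ of points of $Z_{j-1}$ in $D(s')$. Proposition
\ref{prop_Schwarz} applies with $b=1+O(\kappa/s')$. Outside a negligible event
independent of $\psi$, we have $(n!M)^{1/n}\geq s'-C\kappa$. The conditional
expectation of $[\Xi t_{Z_{j-1}}]_{s'}$ is then at least $-C\kappa$. In all
cases, it is at least $-s'$. Integrating in $s'$ as in \eqref{eq_I}, we get
$$-\E\big(I_{s_{j-1}}(t_{Z_{j-1}})\,\big|\,\mF_{s_{j-1}}\big)\preceq C\kappa.$$
By \eqref{eq_soft}, $0\leq[\tT_{Z_{j-1}}-t_{Z_{j-1}}]_{s_{j-1}}\preceq1$. So
the same estimate holds with $\tT$ in place of $t$. Applying \eqref{eq_I2} to
the non-positive function $\tT_{Z_{j-1}}-1$ and using \eqref{eq_step}, we
obtain the claim.

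\medskip
By (N2), $\alpha_0\leq[\psi]_{s_0}+C\delta H$. The claim gives, by induction,
$$\alpha_J\preceq(1-Cr/\sqrt p)\,[\psi]_{s_0}+C\delta H\log p.$$
So outside a negligible event, this inequality holds for all $\psi\in\mN$.
Choose $\psi$ associated with $u_r$ by (N1). From \eqref{eq_dominate}, we get
$$[u]_{s_J}\leq(1-Cr/\sqrt p)\,[u_r]_{s_0}+C\delta H\log p.$$
Since $u_r\leq0$, we have $[u_r]_{s_0}\leq(1-Cr/\sqrt p)\mA_ru_r(y)$. Since
$u\leq0$, the submean inequality on the smallest ball of center $y$ containing
$D(s_J)$ gives $u(y)\leq(1-Cr_0/\sqrt p)[u]_{s_J}+Cr_0^2$. The lemma follows.
\endproof

\begin{proposition}\label{prop_flat}
Put $\Theta:=\delta H(\log p)^2$. Then $\int_X(-u)\,d\mu\preceq C\Theta$.
Moreover, if $H\leq s\leq\epsilon p$ and $r\leq\delta\sqrt s$, then
$[u_r-u]_s\preceq C\Theta$ for every center $x$.
\end{proposition}

\proof
By \eqref{eq_Q}, $(u_{r_0}-u)(x_N)\leq\chi$. So $\int(u_{r_0}-u)\,d\mu$ is
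negligible, and we may replace $u$ by $u_{r_0}$ in both assertions. We work on
the event of Lemma \ref{lem_submean}.

Let $r_1$ be the largest of our radii. Since $u_{r_1}\leq u_{2r_1}$, the lemma
and \eqref{eq_chain} give $\int u_{r_1}d\mu\geq-C\Theta$. The balls of radius
$C_0r$ have the same volume up to a factor $1+O(r/\sqrt p)$. So the lemma also
gives
$$\int u_{2r}\,d\mu\leq(1-Cr/\sqrt p)\int u_r\,d\mu+C\delta H\log p.$$
As $\epsilon$ is small, it follows that
$\int u_{r_1}d\mu\leq\frac12\int u_{r_0}d\mu+C\Theta$. This proves the first
assertion.

If $-H\leq g\leq0$, the operator $\mA_r$ changes $[g]_s$ by at most
$CHr/\sqrt s$. Hence
$[u_{2r}]_s\leq[u_r]_s+CHr/\sqrt s+C\delta H\log p$. Summing over the radii
gives the second assertion.
\endproof

\subsection{Lower bounds for the interpolating section}

We now exclude deep wells. Fix a center $x$ and put $U_s:=\E(u\,|\,\mF_s)$. In
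the two lemmas below, $C_1H\leq s\leq\epsilon p/4$ with $C_1$ large enough.

\begin{lemma}\label{lem_mean}
We have $I_s(U_{4s})\preceq C\delta H+C\sqrt{H/s}\;[-U_{4s}]_{4s}$.
\end{lemma}

\proof
Let $2s\leq s'\leq4s$ and condition on $\mF_{s'}$. Let $Y_0$ be the part of
$Z$ outside $D(s')$. Let $Y$ consist of the $M$ other points and of one extra
independent point of law $\sigma_{s'}$. The hypotheses of Proposition
\ref{prop_converse} hold outside a negligible event. By \eqref{eq_soft}, we
may replace $F$ by $\tF$ in its conclusion.

Put $s'':=s'-C_2\sqrt{Hs}$ and $Y_1:=Y\cap D(s'')$. If $C_2$ is large,
\eqref{eq_kernel} gives $|K|\leq e^{-10H}$ on $Y_0\times Y_1$. We take
$C_1\geq C_2^2$, so that $s''\geq s'/2$. The matrices defining $\tF$ are at
least $e^{-3H}$. Therefore
$$\tF(Y_0+Y_1)\geq\tF(Y_0)+\tF(Y_1)-1.$$
Adding the remaining points one at a time, and using monotonicity, we get
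$$\tF(Y_0+Y)-\tF(Y_0+Y_1)\geq\sum_{y\in Y\setminus Y_1}
\tT_{Y_0+(Y\setminus y)}(y).$$
By exchangeability and \eqref{eq_dominate}, the conditional expectation of
this sum is at least
$(M+1)\int_{\{s''<m\leq s'\}}(U_{s'}-\log N)\,d\sigma_{s'}$. Together with
Lemma \ref{lem_Fekete}, this yields
$$I_s(U_{s'})\preceq C\delta H
+C\int_{\{s''<m\leq s'\}}(-U_{s'})\,d\sigma_{4s}.$$
Take the conditional expectation on $\mF_{4s}$, and then the average over
$s'\in[2s,4s]$. A given point lies in the shell for a fraction at most
$C\sqrt{H/s}$ of the values of $s'$. The lemma follows.
\endproof

\begin{lemma}\label{lem_conc}
We have $I_s(u)\preceq I_s(U_{4s})+C\Theta$.
\end{lemma}

\proof
Take one of our radii $r$ with $\delta\sqrt s/2<r\leq\delta\sqrt s$; note that
$r>r_0$. Take a net $\mN$ for $r$ and for a ball of radius $C\sqrt s$
containing $D(4s)$. Condition on $\mF_{4s}$, with the number $M$ of inner
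points regular. Define $Y_0$ and $Y$ as in the previous proof, with $s'=4s$.
Expectations below are conditional, and $F$ refers to a weight $\psi\in\mN$.

Let $\Phi_\tau$ be the flow of $a_s$. The function
$$\tau\mapsto\E F(Y_0+\Phi_\tau Y)+(M+1)[p\phi\circ\Phi_\tau]_{4s}$$
is subharmonic and independent of $\im\tau$, hence convex. The second
derivative of its last term is $O(Ms)$. The derivative at 0 of its first term
is $(M+1)n4^{-n}I_s(U_{4s})$, whatever $\psi$ is, because $t_Z-u$ is constant.
Put
$$\theta:=\kappa/s,\qquad k:=\theta(M+1),\qquad\tau:=c_1\theta,\qquad
c_2:=n4^{-n}c_1,$$
with a small constant $c_1>0$. Then
\begin{equation}\label{eq_convex}
\E F(Y_0+Y)\leq\E F(Y_0+\Phi_{-\tau}Y)+k\big(c_2I_s(U_{4s})+C\kappa\big).
\end{equation}

For $c_1$ small, we can write
$(\Phi_{-\tau})_*\sigma_{4s}=(1-\theta)\sigma_{4s}+\theta\nu$, where $\nu$ is a
probability measure on $D(4s)$. By \eqref{eq_flow},
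$$\int\psi\,d\nu=[\psi]_{4s}-c_2I_s(\psi)+O(\kappa).$$
Select each point of $Y$ independently with probability $\theta$. Let $Y'$
consist of $Y_0$ and the points not selected. Then $Y_0+\Phi_{-\tau}Y$ has the
law of $Y'$ completed by independent points of law $\nu$, one for each
selected point. By (N2),
$$\E F(Y_0+\Phi_{-\tau}Y)\leq\E F(Y')+k\Big(\int\psi\,d\nu+C\delta H\Big).$$
Combining this with \eqref{eq_convex} and \eqref{eq_soft}, we obtain
$$\frac1k\,\E\big(\tF(Y_0+Y)-\tF(Y')\big)\preceq
[\psi]_{4s}+c_2\big(I_s(U_{4s})-I_s(\psi)\big)+C\delta H.$$
Removing the extra point changes the left hand side by $O(H/k)=O(\delta H)$.
So Lemma \ref{lem_sprinkle} and \eqref{eq_error} give, for the whole net,
$$[\tT_Z]_{4s}\preceq[\psi]_{4s}+c_2\big(I_s(U_{4s})-I_s(\psi)\big)
+C\delta H.$$

Now choose $\psi$ associated with $u_r$ by (N1). By \eqref{eq_dominate},
$$c_2I_s(\psi)\preceq c_2I_s(U_{4s})+[\psi-u]_{4s}+C\delta H.$$
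We have $|I_s(\psi)-I_s(u)|\leq C[\psi-u]_{4s}$, and
$[\psi-u]_{4s}\preceq C\Theta$ by Proposition \ref{prop_flat}. This completes
the proof.
\endproof

\begin{proposition}\label{prop_boot}
For $\delta^{-6n}\leq H\leq p^2$, we have
$\eta(H/2)\leq p^C\big(\eta(H)+e^{-(\log p)^3}\big)$.
\end{proposition}

\proof
Put $s_j:=2^{-j}\epsilon p$ and $\beta_j:=[-u]_{s_j}\geq0$. By Proposition
\ref{prop_flat}, $\beta_j\preceq C\Theta$ for $j\leq2$. If $j\geq2$ and
$s_j\geq C_1H$, then \eqref{eq_I2} and the last two lemmas give
$$\beta_{j+1}\preceq\Big(1+C\sqrt{s_j/p}\Big)\beta_j
+C\sqrt{H/s_j}\;\E(\beta_{j-2}\,|\,\mF_{s_{j-2}})+C\Theta.$$
Over this range of $j$, the sum of $\sqrt{s_j/p}+\sqrt{H/s_j}$ is bounded. By
induction, we reach a scale $s_*\asymp\min(H,p)$ such that, for every center
$x$,
$$[-u]_{s_*}\preceq C\delta H(\log p)^3.$$

Define
$$s:=H\big(\delta(\log p)^3\big)^{1/(n+1)}=H(\log p)^{-3-1/(n+1)}.$$
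We claim that $\int e^{-cu/s}d\mu\leq p^C$ outside a negligible event. If
$s\geq s_*$, then $s\geq cp$ and this is \eqref{eq_Skoda}. Otherwise,
$$[-u]_s\leq(s_*/s)^n[-u]_{s_*}\preceq Cs.$$
Cover $X$ by $p^C$ sets $D(s)$ with different centers. Outside a negligible
event, each of them contains a point where $u\geq-Cs$. The local form of
\eqref{eq_Skoda} gives the claim.

The point $x_N$ is independent of $u$, and $H/s$ is much larger than
$(\log p)^3$. So the event $\{-u(x_N)>H/4\}$ is negligible. By \eqref{eq_Q}
and symmetry, so is $\{Q>H/2\}$. It remains to note that
$\eta(H/2)\leq\eta(H)+H\,\Prob\{Q>H/2\}$.
\endproof

\subsection{Proofs of the main results and further remarks}\mbox{}

\medskip\noindent
{\bf End of the proof of Theorem \ref{th_main}.}
By \eqref{eq_Skoda} and \eqref{eq_Q}, $\Prob\{Q>b\}\leq p^Ce^{-cb/p}$ for all
$b>0$. Hence $\eta(p^2)\leq e^{-(\log p)^3}$. Starting from $H=p^2$, apply
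Proposition \ref{prop_boot} repeatedly. After $O(\log p)$ steps, we reach a
value $H<\delta^{-6n}=(\log p)^A$ such that
\begin{equation}\label{eq_final}
\eta(H)\leq e^{C(\log p)^2-(\log p)^3}\leq e^{-(\log p)^2}.
\end{equation}
So $Q\leq H$ with the required probability. On this event, \eqref{eq_Q} gives
$\Lambda_p\leq Ne^{H/2}\leq e^{(\log p)^A}$.
\hfill$\square$

\medskip\noindent
{\bf Proof of Corollary \ref{cor_speed}.}
With $H$ as in \eqref{eq_final}, we have
$\int(-u)\,d\mu\leq H+\E(\chi\,|\,Z)$. Markov's inequality gives the upper
bound. The estimate for currents follows by the Lelong--Poincar\'e formula.

The lower bound holds for every section of sup-norm 1, because the mean of
$|u|$ on any ball of radius 1 is at least $c$. Otherwise, rescaling normal
charts and using normal families, we would get a holomorphic function $g$ on
the unit ball with $\log|g|^2=|z|^2$, which is absurd.
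\hfill$\square$

\medskip\noindent
{\bf Proof of Proposition \ref{prop_lower}.}
Add an independent point $x_0$ of law $\mu$. Let $w_j$ be the norm of the
Vandermonde determinant of the points other than $x_j$. The variables
$w_0,\ldots,w_N$ are exchangeable and $|\ell_j(x_0)|=w_j/w_0$. If
$\Lambda_p<k$, fewer than $k$ indices $j\neq0$ satisfy $w_j\geq w_0$. At most
$k$ indices can play the role of $0$ in this statement. This proves the first
assertion.

Let $n=1$. Let $g(y,y')$ be the Green function of $\omega$ with mean zero and
with singularity $\log|y-y'|^2$; it is bounded above. The section $f_p$ has a
bounded number of zeros outside $Z$, and $\int u\,d\mu\leq0$. Hence
$u(x_N)\leq\sum_{j<N}g(x_N,x_j)+C$. We conclude by \eqref{eq_Q} and the central
limit theorem, applied conditionally on $x_N$.
\hfill$\square$

\medskip\noindent
{\bf Proof of Theorem \ref{th_smooth}.}
Put $U:=\E u-\sup\E u$. Let $M$ be the number of points of $Z$ in $D(s)$, for
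$1\leq s\leq\epsilon p$. From $b^{1/n}\geq1+(b-1)/n-(b-1)^2$ and
$\operatorname{Var}M\leq\E M$, we get $\E(n!M)^{1/n}\geq s-C$. Proposition
\ref{prop_Schwarz}, applied conditionally on $\mF_s$, then gives
$[\Xi U]_s\geq-C$. By \eqref{eq_I} and \eqref{eq_I2}, for $s\geq2$,
$$[U]_{s/2}\leq\big(1-C\sqrt{s/p}\big)[U]_s+C.$$
Iterate this from $s=\epsilon p$ down to $s\asymp1$ and use the submean
inequality. We obtain $U(x)\leq c[U]_{\epsilon p}+C\log p$ for every center
$x$. The first assertion now follows from \eqref{eq_chain}.

For the second, we have to show that
\begin{equation}\label{eq_var}
\operatorname{Var}\int uv\,d\mu\leq Cp^2(\log p)^2/N
\end{equation}
whenever $|v|\leq1$ and $\int v\,d\mu=0$. For $0\leq k\leq N-2$, freeze
$x_1,\ldots,x_k$. Let $F_k(y,y')$ be the mean of
$F(x_1,\ldots,x_{N-2},y,y')$ over $x_{k+1},\ldots,x_{N-2}$. On real functions
of mean zero, define
$$\mE_k(g,g'):=-\iint F_k(y,y')\,g(y)g'(y')\,d\mu(y)d\mu(y').$$
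This form is positive semi-definite. Indeed, let $f_1,f_2$ be a basis of the
sections vanishing at $N-2$ given generic points and put $w:=f_1/f_2$. Then
$F$ equals $\log|w(y)-w(y')|^2$, up to terms depending on only one of $y,y'$.
The assertion follows because the signed measure $w_*(g\mu)$ has mass zero,
hence non-negative logarithmic energy.

We now bound $\mE_k$ from above. In what follows, $\Delta$, $\nabla$ and the
Sobolev norms refer to the unscaled metric $\omega$. Solving a Poisson
equation, write $g=\dv W$ with $W$ a $(1,0)$-gradient. The function $F$ is
jointly $p\omega$-p.s.h.\ in the $N-k$ free points. Evaluate the corresponding
positive current on the field $(W,\ldots,W)$ and integrate against
$\mu^{\otimes(N-k)}$. After integration by parts, each off-diagonal term
equals $-\mE_k(g,g)$. Let $t$ be the mean of $F$ over all free points but one,
normalized by $\sup t=0$. It is $p\omega$-p.s.h., and the diagonal terms give
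\begin{equation}\label{eq_infrared}
(N-k-1)\,\mE_k(g,g)\leq C\int|W|^2(\Delta t+Cp)\,d\mu.
\end{equation}
For $g=v$, the field $W$ is bounded. So
$\mE_k(v,v)\leq Cp/(N-k-1)$, and in particular
\begin{equation}\label{eq_annealed}
\E\,\mE_k(v,v)=\mE_0(v,v)\leq Cp/N.
\end{equation}

Suppose next that $\|g\|_{L^{8n}}\leq Cp$. Put $b:=C_3p\log p$ and
$t':=1+\max(t/b,-1)$. Then $0\leq t'\leq1$ and $\Delta t'\geq-C$, so
$|\nabla t'|^2\leq\frac12\Delta(t'^2)+C$. Integrating by parts twice, we get
first $\int|W|^2|\nabla t'|^2d\mu\leq C\|W\|^2_{W^{1,2}}$, and then
$$\int|W|^2\Delta t'\,d\mu\leq C\|W\|_{W^{1,2}}^2\leq C\|g\|_{L^2}^2.$$
The remaining part $t-bt'$ contributes to \eqref{eq_infrared} at most a
constant times
$$\big\|\nabla|W|^2\big\|_{L^{8n}}\,\|\nabla t\|_{L^{4n/(4n-1)}}\;
\mu\{t<-b\}^{1/(8n)}\leq Cp^3\,\mu\{t<-b\}^{1/(8n)}.$$
By \eqref{eq_Skoda}, this is $O(p^{-10n})$ for $C_3$ large. Thus
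\begin{equation}\label{eq_quenched}
\mE_k(g,g)\leq\frac{Cp\log p}{N-k-1}\,\|g\|_{L^2}^2+Cp^{-10n}.
\end{equation}

Finally, reveal $x_1,\ldots,x_{N-1}$ in turn. The $(k+1)$-th martingale
increment of $\int uv\,d\mu$ is $g_k(x_{k+1})$, where $g_k$ is the function
$\int F_k(\cdot,y')v(y')\,d\mu(y')$ minus its mean. By \eqref{eq_Skoda},
$\|g_k\|_{L^{8n}}\leq Cp$. The Cauchy--Schwarz inequality gives
$$\|g_k\|_{L^2}^4=\mE_k(v,g_k)^2\leq\mE_k(v,v)\,\mE_k(g_k,g_k).$$
Using \eqref{eq_quenched}, we deduce that
$$\|g_k\|^2_{L^2}\leq\frac{Cp\log p}{N-k-1}\,\mE_k(v,v)+Cp^{-4n}.$$
Take expectations, use \eqref{eq_annealed} and sum over $k$. This gives
\eqref{eq_var}.
\hfill$\square$

\begin{remark}
We did not try to optimize $A$. It is natural to expect that $\Lambda_p$ is
polynomial in $p$ for $n\geq2$, and equal to $N^{1+o(1)}$ for $n\geq3$. Our
method does not prove this: it loses powers of $\log p$, notably at the
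smallest scales in Proposition \ref{prop_boot}.
\end{remark}

\begin{remark}
Analyticity is used for the Gaussian decay in \eqref{eq_kernel} and to
continue the discs beyond the unit circle. We do not know whether Theorem
\ref{th_main} holds for smooth metrics, or for the equilibrium measures of the
weighted compact sets considered in \cite{DMN}.
\end{remark}

\begin{thebibliography}{99}
\small

\bibitem{Berman} R. Berman, K\"ahler--Einstein metrics, canonical random point
processes and birational geometry, arXiv:1307.3634.

\bibitem{Berman2} R. Berman, An invitation to K\"ahler--Einstein metrics and
random point processes, arXiv:2003.11358.

\bibitem{BBW} R. Berman, S. Boucksom and D. Witt Nystr\"om, Fekete points and
convergence towards equilibrium measures on complex manifolds,
{\it Acta Math.} {\bf 207} (2011), 1--27.

\bibitem{Berndtsson} B. Berndtsson, Curvature of vector bundles associated to
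holomorphic fibrations, {\it Ann. of Math.} {\bf 169} (2009), 531--560.

\bibitem{BP} E. Bombieri and J. Pila, The number of integral points on arcs
and ovals, {\it Duke Math. J.} {\bf 59} (1989), 337--357.

\bibitem{CM} A. Cohen and G. Migliorati, Optimal weighted least-squares
methods, {\it SMAI J. Comput. Math.} {\bf 3} (2017), 181--203.

\bibitem{DMN} T.-C. Dinh, X. Ma and V.-A. Nguy\^en, Equidistribution speed for
Fekete points associated with an ample line bundle,
{\it Ann. Sci. \'Ec. Norm. Sup\'er.} {\bf 50} (2017), 545--578.

\bibitem{Donaldson} S. K. Donaldson, Holomorphic discs and the complex
Monge--Amp\`ere equation, {\it J. Symplectic Geom.} {\bf 1} (2002), 171--196.

\bibitem{DH} J. J. Duistermaat and G. J. Heckman, On the variation in the
cohomology of the symplectic form of the reduced phase space,
{\it Invent. Math.} {\bf 69} (1982), 259--268.

\bibitem{FSS} J. Fr\"ohlich, B. Simon and T. Spencer, Infrared bounds, phase
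transitions and continuous symmetry breaking, {\it Comm. Math. Phys.}
{\bf 50} (1976), 79--95.

\bibitem{HX} H. Hezari and H. Xu, Quantitative upper bounds for Bergman
kernels associated to smooth K\"ahler potentials, arXiv:1807.00204.

\bibitem{Hormander} L. H\"ormander, {\it An introduction to complex analysis
in several variables}, 3rd edition, North-Holland, 1990.

\bibitem{Laurent} M. Laurent, Sur quelques r\'esultats r\'ecents de
transcendance, {\it Ast\'erisque} {\bf 198--200} (1991), 209--230.

\bibitem{LO} N. Lev and J. Ortega-Cerd\`a, Equidistribution estimates for
Fekete points on complex manifolds, {\it J. Eur. Math. Soc.} {\bf 18} (2016),
425--464.

\bibitem{MM} X. Ma and G. Marinescu, {\it Holomorphic Morse inequalities and
Bergman kernels}, Birkh\"auser, 2007.

\bibitem{McDiarmid} C. McDiarmid, On the method of bounded differences, in
{\it Surveys in combinatorics}, Cambridge Univ. Press, 1989, 148--188.

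\bibitem{RW} J. Ross and D. Witt Nystr\"om, Homogeneous Monge--Amp\`ere
equations and canonical tubular neighbourhoods in K\"ahler geometry,
arXiv:1403.3282.

\bibitem{Semmes} S. Semmes, Complex Monge--Amp\`ere and symplectic manifolds,
{\it Amer. J. Math.} {\bf 114} (1992), 495--550.

\bibitem{Tian} G. Tian, On K\"ahler--Einstein metrics on certain K\"ahler
manifolds with $C_1(M)>0$, {\it Invent. Math.} {\bf 89} (1987), 225--246.

\bibitem{TW} G. H. Tucci and P. A. Whiting, Asymptotic behavior of the maximum
and minimum singular value of random Vandermonde matrices, arXiv:1202.3184.

\bibitem{Yau} S.-T. Yau, On the Ricci curvature of a compact K\"ahler manifold
and the complex Monge--Amp\`ere equation I, {\it Comm. Pure Appl. Math.}
{\bf 31} (1978), 339--411.

\end{thebibliography}
\end{document}
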